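\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{On the pinned distance problem for well-distributed sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the pinned Falconer conjecture, with the sharp threshold $d/2$, for the compact sets built from arbitrary well-distributed point sets in $\RR^d$, $d\ge 4$. For such sets in the plane we lower the threshold from $5/4$ to $7/6$, for every smooth positively curved norm.
\end{abstract}

\maketitle

\section{Introduction}

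The distance set of $E\subset\RR^d$ pinned at a point $x$ is
$$\Delta_x(E)=\{|x-y|: y\in E\},$$
and $\Delta(E)$ is the union of these sets over $x\in E$. Falconer's conjecture \cite{F} says that $\Delta(E)$ has positive length when $E$ is compact and $\dim_H E>d/2$. It was recently proved by OpenAI \cite{O1}; see \cite{ILLLR} for an exposition and \cite{W} for curved norms. These proofs let both endpoints vary. The pinned conjecture asks, under the same hypothesis, for one point $x\in E$ with $|\Delta_x(E)|>0$. The thresholds in the literature are $5/4$ in the plane, due to Guth, Iosevich, Ou and Wang \cite{GIOW}, and $\frac d2+\frac14-\frac1{8d+4}$ for $d\ge3$, due to Du, Ou, Ren and Zhang \cite{DORZ}.

A basic difficult case is that of sets which look $d$-dimensional down to some scale and then stop branching. Such sets are extremal for the multiscale projection method (see \cite{Sh}), and the improvement of $5/4$ by Gan, Liu and Wu \cite{GLW} excludes them. They are the subject of this paper.

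Fix $A\ge1$. A \emph{$q$-net} is a $1/q$-separated subset of $\RR^d$ which comes within $A/q$ of every point. Let $d/3<s<d$, let $q_1$ be large in terms of $A,d,s$, let $q_{k+1}\ge q_k^{k+2}$, and let $P_k$ be any $q_k$-net. We call
$$E=[0,1]^d\cap\bigcap_{k\ge1}\big\{x:\dist(x,P_k)\le q_k^{-d/s}\big\}$$
a \emph{well-distributed set of dimension $s$}. The usual mass distribution argument gives $\dim_HE=s$. The nets need have no arithmetic structure.

\begin{theorem}\label{main}
Let $d\ge4$. If $E\subset\RR^d$ is a well-distributed set of dimension $s>d/2$, then $|\Delta_x(E)|>0$ for some $x\in E$.
\end{theorem}

The threshold is sharp. If $P_k=q_k^{-1}\ZZ^d$ and $s<d/2$, then $E$ is Falconer's example, and $|\Delta(E)|=0$.

The discrete form of Theorem \ref{main} counts almost isosceles triangles. For a finite set $P$, let $T_\delta(P)$ be the number of $(x,y,y')\in P^3$ for which the distances from $x$ to $y$ and to $y'$ differ by at most $\delta$. A random set has $T_\delta(P)$ of order $\delta(\#P)^3$.

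\begin{theorem}\label{discrete}
Let $d\ge4$ and $\epsilon>0$. If $P\subset[0,1]^d$ is $1/q$-separated and $q^{-2+\epsilon}\le\delta\le1$, then $T_\delta(P)\le C_{d,\epsilon}\,\delta q^{3d}$.
\end{theorem}

The grid has only $O(q^2)$ distances, so the exponent $-2$ cannot be lowered.

\subsection{The plane and other norms}
Call a norm \emph{curved} if its unit sphere is $C^\infty$ and has positive curvature.

\begin{theorem}\label{plane}
Measure distances in $\RR^2$ by a curved norm.
\begin{enumerate}
\item[(a)] If $E$ is a well-distributed set of dimension $s>7/6$, then $|\Delta_x(E)|>0$ for some $x\in E$.
\item[(b)] If $P\subset[0,1]^2$ is $1/q$-separated and $q^{-12/7+\epsilon}\le\delta\le1$, then $T_\delta(P)\le C\delta q^6$, where $C$ depends on $\epsilon$ and the norm.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{erdos}
Let $P\subset[0,1]^d$ consist of $N$ points with mutual distances $\gtrsim N^{-1/d}$. Put $D=N^{2/d-\epsilon}$ for the Euclidean norm with $d\ge4$, and $D=N^{6/7-\epsilon}$ for a curved norm with $d=2$. Then for at least $99\%$ of the points $x\in P$, the set $\Delta_x(P)$ contains $\gtrsim D$ numbers which are $1/D$-separated.
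\end{corollary}

In the plane this improves the exponent $4/5$ of \cite[Corollary 1.5]{GIOW}. If the distances are only required to be distinct, much is known by combinatorial and algebraic methods. See \cite{O2} for the exponent $1-\epsilon$ in the Euclidean plane, \cite{AlQ,MS} for other planar norms, and \cite{ST} for well-distributed sets in $\RR^d$. Counts of distinct distances do not give the separation, which is what Falconer's problem needs.

We do not prove the pinned conjecture for arbitrary compact sets. Among well-distributed sets, we leave open the dimension $d=3$ and the planar range $1<s\le7/6$.

\subsection{The main obstacle}
The induction in \cite{O1} alternates between a Fourier integral and a positive count of pairs with equal distances. With a pin, its Fourier step produces coefficients which depend on the frequency, and positivity is lost. We use two different arguments in its place.

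For $d\ge4$, the Fourier transform of the squared distances from $x$ is the restriction of a Schr\"odinger solution $u$ to the ray through $(1,x)$. If many pins are bad, then $u$ is large on a subset $\Xi$ of the cone over the pins. The duality argument of Hal\'asz and Montgomery \cite{Mo} (compare \cite{Bo}) shows that $u$ is then fairly large on $\Xi-\Xi$. Decoupling limits the size of the set where $u$ is large, so it suffices to show that $\Xi$ has small additive energy. Additive quadruples in the cone come from coplanar quadruples of pins. We count these by a fourth moment estimate for the Radon transform, Theorem \ref{radon}. Decoupling and Theorem \ref{radon} each give the required bound starting at $d=4$.

In the plane we follow \cite{Liu,GIOW} and pass to waves $u_r$ whose spectra lie on dilates of a curve. The argument of \cite{GIOW} treats each radius $r$ separately. We estimate the variance in $x$ of a square function which is also integrated in $r$, and gain from orthogonality between radii. This variance is an analogue of the bisector energy of \cite{LSZ,MPPRS}. The splitting of a square function into high and low frequencies is as in \cite{GMW}, and the orthogonality is of C\'ordoba's type \cite{Co}.

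Section \ref{sec:setup} reduces the theorems to two estimates. Section \ref{sec:radon} proves the bound for the Radon transform. Sections \ref{sec:high} and \ref{sec:plane} prove the two estimates, and Section \ref{sec:erdos} proves Corollary \ref{erdos}.

\section{Setup and outline of the main estimates}\label{sec:setup}

We write $e(t)=e^{2\pi it}$, and $X\lessapprox Y$ if $X\le C_\epsilon R^\epsilon Y$ for all $\epsilon>0$. Measures are finite and positive, and $\|\mu\|$ is the mass of $\mu$.

For $q\ge1$, a measure on $[0,1]^d$ is \emph{$q$-spread} if it gives mass at most $q^{-d}$ to each half-open axis-parallel cube of side $1/q$. Up to a constant factor, it is then $q'$-spread for $1\le q'\le q$. Let $I_\rho(\mu)=\sum_Q\mu(Q)^2$, where $Q$ runs over the grid of cubes of side $1/\rho$. By Plancherel's theorem,
\begin{equation}\label{L2}
\int_{|\xi|\lesssim\rho}|\hat\mu|^2\lesssim\rho^dI_\rho(\mu).
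\end{equation}
If $\mu$ is $q$-spread and $\rho\ge1$, then $I_\rho(\mu)\lesssim\min(\rho,q)^{-d}\|\mu\|$.

For $d\ge4$ put $\Phi(z)=|z|^2$ and $w=1$. For $d=2$ let $\Phi$ be the given norm, and let $w$ be the smooth positive function on $\RR^2\setminus\{0\}$ defined in \eqref{stat}. We study
$$\EE(R)=\int\!\!\int_R^{2R}\Big|\int e\big(r\Phi(x-y)\big)w(x-y)\,d\mu(y)\Big|^2dr\,d\nu(x).$$
Call $\mu,\nu$ a \emph{separated pair} if their supports have diameter at most $10^{-3}$ and lie at distance at least $1/10$ from each other.

\begin{proposition}\label{est1}
Let $d\ge4$ and $R^{1/2}\le q\le R$. If $\mu,\nu$ are $q$-spread, then $\EE(R)\lessapprox(R/q^2)^{d/6}$.
\end{proposition}

\begin{proposition}\label{est2}
Let $d=2$ and $R^{7/12}\le q\le R^{2/3}$. If $\mu,\nu$ are a separated pair of $q$-spread measures, then $\EE(R)\lessapprox R^{7/12}/q$.
\end{proposition}

Put $\kappa=1/2$ for $d\ge4$ and $\kappa=7/12$ for $d=2$. Since $q$ may be decreased, the propositions give, for each $\eta>0$, a number $c(\eta)>0$ with
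\begin{equation}\label{decay}
\EE(R)\lesssim R^{-c(\eta)}\qquad\text{whenever } R\ge 1,\ q\ge R^{\kappa+\eta}.
\end{equation}
Let $m_x$ be the image of $w(x-y)\,d\mu(y)$ under $y\mapsto\Phi(x-y)$. The innermost integral in $\EE(R)$ is $\hat m_x(-r)$.

\begin{proof}[Proof of Theorems \ref{discrete} and \ref{plane}(b) using the propositions]
We have
$$m_x\times m_x\{(a,b):|a-b|\lesssim\delta\}\lesssim\delta\int_{|r|\le1/\delta}|\hat m_x(r)|^2dr.$$
For $q$-spread measures and $\delta\ge q^{-1/\kappa+\epsilon}$, we can sum \eqref{decay} over dyadic $R\le1/\delta$. So the $\nu$-integral of the left side is $O(\delta)$. Theorem \ref{discrete} follows by taking $\mu=\nu=c\,q^{-d}\sum_{p\in P}\delta_p$.

In the plane we must reduce to separated pairs. An annulus of width $\delta\ge1/q$ contains $O(\delta q^2)$ points of $P$, so assume $\delta<1/q$. There are $O(q^2)$ triples with $\Phi(x-y)\lesssim1/q$. For each larger dyadic $t$, consider the triples with $\Phi(x-y)\sim t$, and tile the plane by squares of side $ct$. Given $x$, the points $y,y'$ lie in $O(1)$ squares. After sorting distances into $\delta$-intervals, Cauchy--Schwarz lets us assume that $y,y'$ lie in the same square. There are $O(t^{-2})$ pairs of squares, and each dilates to a separated pair. Each therefore contributes
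$$\lesssim(qt)^6\max\big(\delta/t,(qt)^{-12/7+\epsilon}\big)\lesssim t^4\delta q^6$$
triples. Now sum over the pairs and over $t$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{plane}(a) using the propositions]
Put $\delta_k=q_k^{-d/s}$. Let $\mu_0$ be a smooth probability measure on a very small ball inside the unit cube. To obtain $\mu_k$ from $\mu_{k-1}$, move each point to a nearest point of $P_k$, and then convolve with a smooth bump of radius $\delta_k/2$. All the steps after the $k$th move mass by a total of at most $2(A+1)/q_{k+1}$, which is at most $\delta_k/2$ for $k\ge1$. So $\mu_k$ converges to a probability measure $\mu$ on $E$. Construct $\nu$ in the same way from another ball, so that $\mu,\nu$ are a separated pair.

Since $s>d\kappa$, there is $\eta>0$ with $(1+\eta)(\kappa+\eta)\le s/d$. Every large $R$ lies in one of the following two ranges, for some $k$.

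Suppose $q_k^{1/2}\le R\le\delta_k^{-1-\eta}$. The density of $\mu_{k-1}$ is $O(\delta_{k-1}^{-d})=R^{o(1)}$, so $R^{-o(1)}\mu$ is $q_k$-spread. The same holds for $\nu$. Since $q_k\ge R^{\kappa+\eta}$, we get $\EE(R)\le R^{-c(\eta)+o(1)}$ from \eqref{decay}.

Suppose $\delta_k^{-1-\eta}\le R\le q_{k+1}^{1/2}$. Replacing $\mu$ by $\mu_k$ changes $\hat m_x(r)$ by $O(R/q_{k+1})=O(1/R)$. The measure $\mu_k$ is an average of smooth bumps at scale $\delta_k$, on which $|\nabla_y\Phi(x-y)|\sim1$. Its contribution is thus $O_j((R\delta_k)^{-j})$ for every $j$. Hence $\EE(R)\lesssim1/R$.

Summing over dyadic $R$, we see that $m_x$ has an $L^2$ density for $\nu$-almost every $x$. Since $m_x\ne0$, this gives $|\Delta_x(E)|>0$.
\end{proof}

\section{A fourth moment estimate for the Radon transform}\label{sec:radon}

Write $x=(x',x_d)$ and $\HH=[-1,1]^{d-1}\times\RR$. For $(v,t)\in\HH$ and $R>0$, put
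$$S_R\nu(v,t)=R\,\nu\{x:|x_d-v\cdot x'-t|\le1/R\}.$$

\begin{theorem}\label{radon}
Let $d\ge4$. There is $C_0=C_0(d)$ such that, for $q$-spread $\nu$ and $1\le R\le q^2$,
$$\int_{S_R\nu>C_0}(S_R\nu)^4\lessapprox Rq^{-d}\|\nu\|.$$
\end{theorem}

We use the high-low method of Guth, Solomon and Wang \cite{GSW}, in the following form.

\begin{lemma}\label{highlow}
For any measure $\nu$ on $\RR^d$ and $0<q\le R$, there is a function $h$ on $\HH$ with $S_R\nu\le C_1S_q\nu+|h|$ and $\|h\|_2^2\lesssim R\,I_q(\nu)$. Here $C_1=C_1(d)\ge 1$.
\end{lemma}

\begin{proof}
For a Schwartz function $D$ on $\RR$, Plancherel's theorem in $t$ and \eqref{L2} give
\begin{equation}\label{planch}
\begin{split}
\int_\HH\Big|\int D(x_d-v\cdot x'-t)\,d\nu\Big|^2
&=\iint|\hat D(-\tau)|^2|\hat\nu(-\tau v,\tau)|^2\,dv\,d\tau\\
&\lesssim\sum_{\rho\in2^\ZZ}\rho I_\rho(\nu)\sup_{|\tau|\sim\rho}|\hat D(\tau)|^2.
\end{split}
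\end{equation}
We may assume $R\ge4q$. Take smooth functions $\phi,\eta$ with $1_{[-1,1]}\le\phi\le1_{[-2,2]}$, with $\eta$ supported in $[-\frac12,\frac12]$, and with $\hat\eta(\tau)=1+O(|\tau|^d)$. Let $k=R\phi(R\,\cdot)$ and $k_0=k*q\eta(q\,\cdot)$. Then $|k_0|\lesssim q1_{[-1/q,1/q]}$, so $k_0$ contributes at most $C_1S_q\nu$. Let $h$ be the contribution of $D=k-k_0$. We have
$$|\hat D(\tau)|\lesssim\min\big((|\tau|/q)^d,1,R/|\tau|\big),\qquad I_\rho(\nu)\lesssim\max\big(1,(q/\rho)^d\big)I_q(\nu),$$
and \eqref{planch} finishes the proof.
\end{proof}

If $\nu$ is $q$-spread, then $S_\rho\nu\le C_2(d)$ for all $\rho\le q$. Put $C_0=2C_1C_2$. By Lemma \ref{highlow}, for all $R>0$,
\begin{equation}\label{second}
\int_{S_R\nu>C_0}(S_R\nu)^2\lesssim Rq^{-d}\|\nu\|.
\end{equation}
Let $B(R,q)$ be the least constant for which
$\int_{S_R\nu>C_0}(S_R\nu)^4\le B(R,q)\|\nu\|$
holds for all $q$-spread $\nu$.

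\begin{lemma}\label{recur}
Let $2\le K\le H\le q\le R$ and $R'=R/(3dH)$. With a constant depending only on $d$,
$$B(R,q)\lesssim B(R/K,q)+K^dH^2Rq^{-d}+K^dH^{3-d}B(R',q)^{1/2}B(R',q/H)^{1/2}.$$
\end{lemma}

\begin{proof}
Let $C_3=C_3(d)$ be large. By \eqref{second}, the set where $C_0<S_R\nu\le C_3H$ is accounted for by the middle term. We consider the set where $S_R\nu>C_3H$.

Cover $\HH$ by boundedly overlapping cubes $\Box\subset\HH$ of side $2H/R$. If $\Box$ has center $(v_0,t_0)$, put
$$\Pi_\Box=\{x\in[0,1]^d:|x_d-v_0\cdot x'-t_0|\le(d+1)H/R\},\qquad m_\Box=\tfrac RH\,\nu(\Pi_\Box).$$
At each point of $\Box$ we have $S_R\nu\le Hm_\Box$ and $m_\Box\le3d\,S_{R'}\nu$. So only cubes with $m_\Box>C_3$ matter, and all sums below are over these cubes. They satisfy
\begin{equation}\label{mbox}
\sum|\Box|m_\Box^2\lesssim Rq^{-d}\|\nu\|,\qquad\sum|\Box|m_\Box^4\lesssim B(R',q)\|\nu\|.
\end{equation}

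Let $\nu'$ be the image of $\nu|_{\Pi_\Box}$ under $x\mapsto(x',\frac RH(x_d-v_0\cdot x'-t_0))$. If we identify $\Box$ with $[-1,1]^d$, then on $\Box$
$$S_R\nu=\tfrac RHS_H\nu',\qquad S_{R/K}\nu\ge\tfrac RHS_{H/K}\nu'.$$
The grid cubes of side $1/H$ pull back to plates $p$ of width $1/H$ and thickness $1/R$. Only $O(H^d)$ of them meet $\Pi_\Box$. Put $a_p=RH^{d-1}\nu(p)$. Apply Lemma \ref{highlow} to $\nu'$ with the scales $H/K\le H$, and use $I_{H/K}\lesssim K^dI_H$. On $\Box$ this gives
$$S_R\nu\le C_1S_{R/K}\nu+|h_\Box|,\qquad\frac1{|\Box|}\int_\Box|h_\Box|^2\lesssim K^dH^{1-d}\cdot H^{-d}\sum_pa_p^2.$$
Where $S_R\nu\le2C_1S_{R/K}\nu$, we have $S_{R/K}\nu>C_0$, and the total contribution is $\lesssim B(R/K,q)\|\nu\|$. Elsewhere $(S_R\nu)^4\le4H^2m_\Box^2|h_\Box|^2$, and the total contribution is
$$\lesssim K^dH^{3-d}\sum_\Box|\Box|\,m_\Box^2\,H^{-d}\sum_pa_p^2.$$
The plates with $a_p\le C_3$ are handled by the first bound in \eqref{mbox}. For the others, Cauchy--Schwarz and the second bound in \eqref{mbox} reduce the lemma to
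\begin{equation}\label{plates}
\sum_\Box|\Box|\,H^{-d}\sum_{a_p>C_3}a_p^4\lesssim B(R',q/H)\|\nu\|.
\end{equation}

For a grid cube $Q$ of side $1/H$, let $\nu^Q$ be $H^d\nu|_Q$, rescaled to the unit cube. It is $q/H$-spread. Each plate meets $O(1)$ such cubes, and so it has a fixed proportion of its mass in one of them. After rescaling this $Q$, the plate has thickness $H/R$. It follows that $S_{R'}\nu^Q\gtrsim a_p$ on a set of measure $\sim|\Box|$, consisting of pairs $(v,t)$ within $O(H/R)$ of the parameters of the rescaled plate. For fixed $Q$ these sets overlap boundedly. Indeed, $(v,t)$ determines $v_0$ and the position of the plate, and hence $(\Box,p)$, up to $O(1)$ choices. If $C_3$ is large, the left side of \eqref{plates} is therefore
$$\lesssim H^{-d}\sum_QB(R',q/H)\|\nu^Q\|=B(R',q/H)\|\nu\|.\qedhere$$
\end{proof}

The two factors in the last term of Lemma \ref{recur} move the ratio $R/q^2$ in opposite directions. To exploit this, we allow the induction hypothesis to lose a slowly bending function of that ratio.

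\begin{proof}[Proof of Theorem \ref{radon}]
Fix $\epsilon>0$. Choose $K$ large in terms of $d$, and then $H$ large in terms of $K$ and $\epsilon$. For small $\eta>0$, let $\Psi(x)=(1+x^\eta)^{d/\eta}$. This function is increasing, and $\Psi(x)\ge\max(1,x^d)$. With $a=H^\eta$ and $y>0$,
$$(1+ay)(1+y/a)\le\frac{2+a+a^{-1}}4(1+y)^2=\big(1+O(\eta^2\log^2H)\big)(1+y)^2.$$
So we can fix $\eta$ such that $\Psi(Hx)\Psi(x/H)\le2\Psi(x)^2$ for all $x>0$. We claim that, for a large constant $A_0$, all $R>0$ and all $q\ge1$,
$$B(R,q)\le F(R,q):=A_0R^{1+\epsilon}q^{-d}\,\Psi(R/q^2).$$
Since $\Psi(R/q^2)\le\Psi(1)$ for $R\le q^2$, the claim implies the theorem.

If $R\le q$, then $B(R,q)=0$. If $q<R$ and $q\le H$, the trivial bound $B(R,q)\lesssim R^3$ suffices, because $\Psi(x)\ge x^d$. In the remaining case we use induction on $\lceil\log_2R\rceil$. Lemma \ref{recur} gives
$$B(R,q)\le C_d\big(K^{-1}+K^dH^2A_0^{-1}+K^dH^{2-d/2-\epsilon}\big)F(R,q).$$
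As $d\ge4$, our choices of $K$, $H$ and $A_0$ make this at most $F(R,q)$.
\end{proof}

\section{Proof of Proposition \ref{est1}}\label{sec:high}

For $(r,\zeta)\in\RR\times\RR^d$, let $u(r,\zeta)=\int e(r|y|^2-2\zeta\cdot y)\,d\mu(y)$. Then
$$\EE(R)=\int\!\!\int_R^{2R}|u(r,rx)|^2\,dr\,d\nu(x).$$
Fix a Schwartz function $\eta$ on $\RR^{d+1}$, with spectrum in the unit ball, such that $|\eta|\ge1$ on $B(0,10d)$. Put $f=u\,\eta(\cdot/R)$.

We recall the decoupling theorem of Bourgain and Demeter \cite{BD}. Suppose that $f=\sum f_\theta$, where $\hat f_\theta$ is supported in the $R^{-1}$-neighborhood of the part of a truncated elliptic paraboloid in $\RR^{d+1}$ over the $R^{-1/2}$-cube $\theta$. Then, for $p\ge2(d+2)/d$,
$$\|f\|_p\lessapprox R^{\frac d4-\frac{d+2}{2p}}\Big(\sum_\theta\|f_\theta\|_p^2\Big)^{1/2}.$$

\begin{lemma}\label{L3}
$\|f\|_3^3\lessapprox R^dq^{-d}$.
\end{lemma}

\begin{proof}
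Let $f_\theta$ be the part of $f$ coming from $\mu|_\theta$. Since $q\ge R^{1/2}$, we have $\|f_\theta\|_\infty\lesssim\mu(\theta)\lesssim R^{-d/2}$. Since $q\le R$, Plancherel's theorem in $\zeta$ gives $\|f_\theta\|_2^2\lesssim R^{d+1}q^{-d}\mu(\theta)$. Hence $\|f_\theta\|_3^3\lesssim Rq^{-d}$. For $d\ge4$ we may decouple with $p=3$. There are $O(R^{d/2})$ cubes, so
$$\|f\|_3^3\lessapprox R^{\frac{3d}4-\frac{d+2}2}\cdot R^{\frac{3d}4}\cdot Rq^{-d}=R^dq^{-d}.\qedhere$$
\end{proof}

For a measure $\lambda$ on $\RR^{d+1}$, define its additive energy by
$$\mathbb E_\rho(\lambda)=\lambda^4\{(\xi_1,\xi_2,\xi_3,\xi_4):|\xi_1-\xi_2-\xi_3+\xi_4|\le\rho\}.$$

\begin{lemma}\label{energy}
Let $\nu$ be $R^{1/2}$-spread. Let $\Xi\subset[R,2R]\times[0,1]^d$ be a Borel set whose fiber over each $x$ has length at most $M$. Let $\lambda$ be the image of $1_\Xi\,dr\,d\nu(x)$ under $(r,x)\mapsto r(1,x)$. Then
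$$\mathbb E_1(\lambda)\lessapprox M\|\nu\|R^{-d/2}.$$
\end{lemma}

\begin{proof}
Take $\psi\in C_c^\infty(0,\infty)$ with $\psi\ge1_{[1/2,4]}$, and let $\lambda_0$ be the image of $\psi(r/R)\,dr\,d\nu(x)$. We first compare $\lambda$ with $\lambda_0$.

Write $\xi_i=r_i(1,x_i)$. Let $n(r_1,x_1)$ be the $(dr\,d\nu)^3$-measure of the triples $(r_i,x_i)_{i=2}^4$ with $r_i\in[R,2R]$ and $|\xi_1-\xi_2-\xi_3+\xi_4|\le1$. Define $\tilde n$ in the same way, with $[R/2,4R]$ and $2$ in place of $[R,2R]$ and $1$. Multiplying all the $r_i$ by $r/r_1$ shows that $n(r_1,x_1)\le8\tilde n(r,x_1)$ for all $r,r_1\in[R,2R]$. Average in $r$, and integrate over $(r_1,x_1)\in\Xi$. This gives
\begin{equation}\label{homog}
\mathbb E_1(\lambda)\lesssim\frac MR\,\mathbb E_2(\lambda_0)\lesssim\frac MR\int_{[-1,1]^{d+1}}|\hat\lambda_0|^4.
\end{equation}

We have $\hat\lambda_0(b,V)=R\int\hat\psi(R(b+V\cdot x))\,d\nu(x)$. By symmetry, we may restrict to the region where $V_d=\max_i|V_i|$. There we write $(b,V)=a(-t,-v,1)$, with $0<a\le1$ and $(v,t)\in\HH$. The Jacobian is $a^d$, so the last integral in \eqref{homog} is
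\begin{equation}\label{polar}
\lesssim\int_0^1a^{d-4}\|X_{aR}\|_{L^4(\HH)}^4\,da,\qquad X_\rho(v,t)=\rho\int\hat\psi\big(\rho(x_d-v\cdot x'-t)\big)\,d\nu(x).
\end{equation}
By \eqref{planch}, $\|X_\rho\|_2^2\lesssim\rho I_\rho(\nu)$. Also
$$|X_\rho(v,t)|\lesssim\sum_{k\in\ZZ}(1+k^2)^{-1}S_\rho\nu(v,t+k/\rho).$$
For $\rho\le R^{1/2}$ this is $O(\min(\rho,1))$. For $R^{1/2}\le\rho\le R$, Theorem \ref{radon} bounds it by $C+g$ with $\|g\|_4^4\lessapprox R^{1-d/2}\|\nu\|$, and then $|X_\rho|^4\lesssim|X_\rho|^2+g^4$. Altogether,
$$\|X_\rho\|_4^4\lessapprox\|\nu\|\cdot
\begin{cases}\rho^3,&\rho\le1,\\ \rho^{1-d},&1\le\rho\le R^{1/2},\\ R^{1-d/2},&R^{1/2}\le\rho\le R.\end{cases}$$
So \eqref{polar} is $\lessapprox(R^{3-d}+R^{1-d/2})\|\nu\|$. Since $d\ge4$, the second term dominates, and \eqref{homog} gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{est1}]
Sort the pairs $(r,x)$ dyadically by the size $\gamma$ of $|u(r,rx)|$. For each $\gamma$, sort the points $x$ by the length $M$ of the corresponding set of $r$. The classes with $\gamma\le R^{-d}$ or $M\le R^{-d}$ are negligible, and $O(\log^2R)$ classes remain. Fix one, call it $\Xi$, and restrict $\nu$ to its points $x$. The measure $\lambda$ of Lemma \ref{energy} has mass $m\sim M\|\nu\|$, and the class contributes $\sim\gamma^2m$ to $\EE(R)$.

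Choose $c(\xi)$ of modulus one with $cu=|u|$. By Cauchy--Schwarz in $y$,
$$(\gamma m)^2\lesssim\int\Big|\int c(\xi)\,e\big(\xi\cdot(|y|^2,-2y)\big)\,d\lambda(\xi)\Big|^2d\mu(y)\le\iint|f(\xi-\xi')|\,d\lambda(\xi)\,d\lambda(\xi').$$
The spectrum of $f$ is bounded, so $|f|\lesssim|f|*\phi$ with $\phi(\xi)=(1+|\xi|)^{-10d}$. Let $\tilde\lambda$ be the reflection of $\lambda$, and put $g=\lambda*\tilde\lambda*\phi$. Then $\|g\|_1\lesssim m^2$, and Lemma \ref{energy} gives $\|g\|_2^2\lesssim\mathbb E_1(\lambda)\lessapprox mR^{-d/2}$. By H\"older's inequality and Lemma \ref{L3},
$$(\gamma m)^2\lesssim\|f\|_3\|g\|_{3/2}\le\|f\|_3\|g\|_1^{1/3}\|g\|_2^{2/3}\lessapprox(R/q)^{d/3}\,m\,R^{-d/6}.$$
Thus $\gamma^2m\lessapprox(R/q^2)^{d/6}$.
\end{proof}

\section{Proof of Proposition \ref{est2}}\label{sec:plane}

We may assume that $R$ is large. Put
$$N=q^2,\qquad\alpha=R^{-1/6},\qquad\Gamma=NR^{-7/6}=\alpha N/R\ge1.$$
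We must show that $\EE(R)\lessapprox\Gamma^{-1/2}$.

Split the grid of $1/q$-squares into four parity classes, and choose a $\mu$-random point in each square. As $\EE(R)^{1/2}$ is a seminorm in $\mu$, this reduces us to
$$\mu=N^{-1}\sum_{y\in P}c_y\delta_y,\qquad0\le c_y\le1,$$
where $P$ is $1/q$-separated. We call a quantity negligible if it is $O(R^{-100})$, and we omit negligible terms.

\subsection{Waves}
Let $n(\omega)=(\cos\omega,\sin\omega)$, $n^\perp=n'$, and $\gamma(\omega)=\nabla\Phi(n(\omega))$. Since the norm is curved,
$$\gamma\cdot n>0,\qquad\gamma'=\varkappa\,n^\perp\quad\text{with }\varkappa>0\text{ smooth}.$$
If $z=|z|n(\omega_z)$, then $\omega\mapsto\gamma(\omega)\cdot z$ has only the critical points $\omega_z$ and $\omega_z+\pi$. They are nondegenerate, with values $\pm\Phi(z)$. Let $\chi$ be a smooth cutoff to a short interval, equal to $1$ at the angles $\omega_z$ of all $z=x-y$ with $x\in\operatorname{supp}\nu$ and $y\in\operatorname{supp}\mu$. For these $z$, stationary phase gives
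\begin{equation}\label{stat}
\begin{gathered}
r^{1/2}\int e(r\gamma(\omega)\cdot z)\chi(\omega)\,d\omega=e\big(r\Phi(z)-\tfrac18\big)w(z)+O(r^{-1}),\\
w(z):=(|z|\varkappa(\omega_z))^{-1/2}.
\end{gathered}
\end{equation}

An \emph{arc} is an interval $\sigma$ together with an amplitude $a_\sigma$, supported in $\sigma$, such that $|a_\sigma^{(k)}|\lesssim_k|\sigma|^{-k}$. We subdivide an arc by multiplying its amplitude by a smooth partition of unity. Put
$$u_{r,\sigma}(x)=\int e(r\gamma(\omega)\cdot x)\,\hat\mu(r\gamma(\omega))\,a_\sigma(\omega)\,d\omega.$$
Plancherel's theorem on parallel lines shows that, for any disk $B$ of radius $\rho$,
\begin{equation}\label{AH}
\int_B|u_{r,\sigma}|^2\lesssim\frac\rho r\int|\hat\mu(r\gamma(\omega))|^2|a_\sigma(\omega)|^2\,d\omega.
\end{equation}
Fix a real Schwartz function $\eta$ with spectrum in the unit disk and $\eta\ge1$ on $[0,1]^2$. For an arc of length $\sim\vartheta$, define its energy density by
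$$\mathsf e_\sigma(r,x)=\big(|\eta u_{r,\sigma}|^2*\phi_\vartheta\big)(x),\qquad\phi_\vartheta=\vartheta^{-2}\phi(\cdot/\vartheta).$$
Here $\phi$ is the modulus of a Schwartz function whose Fourier transform equals $1$ on a sufficiently large disk.

\subsection{The energy does not concentrate}

\begin{lemma}\label{conc}
Let $R^{-1/2}\lesssim\vartheta\lesssim\alpha$ and $(\alpha\vartheta)^{-1}\lesssim H\lesssim R^{11/12}$. Let $\sigma$ run over boundedly overlapping arcs of length $\sim\vartheta$, and let $J$ run over boundedly overlapping intervals of length $\sim H$ which meet $[R,2R]$. Then
$$\sum_\sigma\sum_J\int\Big(\int_J\mathsf e_\sigma(r,x)\,dr\Big)^2dx\lessapprox\Gamma^2\,\frac{\vartheta H}{RN^2}.$$
\end{lemma}

\begin{proof}
Let $\gamma_\sigma$ and $n^\perp_\sigma$ be the values at the center of $\sigma$. Let $a$ be any amplitude adapted to $\sigma$, and let $r\sim R$. By van der Corput's lemma,
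\begin{equation}\label{size}
\Big|\int e(r\gamma(\omega)\cdot z)a(\omega)\,d\omega\Big|^2\lesssim\min\Big(\vartheta^2,\frac1{R|z|}\Big).
\end{equation}
By integration by parts, this integral is negligible unless
\begin{equation}\label{tube}
|n_\sigma^\perp\cdot z|\lessapprox\vartheta|z|+\frac1{R\vartheta}.
\end{equation}

\emph{Reduction to a count.} Because $\eta$ decays rapidly, only $|x|\lessapprox1$ matters. By \eqref{tube}, only the points of
$$T=T(x,\sigma)=\{y\in P:|n_\sigma^\perp\cdot(x-y)|\lessapprox\vartheta\}$$
contribute to $\mathsf e_\sigma(r,x)$. Since $\vartheta\gtrsim1/q$, we have $\#T\lessapprox\vartheta N$. Let $\psi\ge0$ be a smooth compactly supported bump, equal to $1$ on a large interval about $0$, and put
$$k_\sigma(r_0,z)=\frac1H\iint\psi\Big(\frac{r-r_0}H\Big)\,e(r\gamma(\omega)\cdot z)\,|a_\sigma(\omega)|^2\,d\omega\,dr.$$
Apply \eqref{AH} to $\mu|_T$, with $\rho\lessapprox\vartheta$. For every $r_0\in J$ this gives
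$$\int_J\mathsf e_\sigma(r,x)\,dr\lessapprox\frac H{R\vartheta N^2}\sum_{y,y'\in T}c_yc_{y'}k_\sigma(r_0,y-y').$$
Square this, apply Cauchy--Schwarz in $y$, and separate the term $y'=y$. Then average over $r_0\in J$ and sum over $J$. Finally, integrate in $x$, noting that each $y$ belongs to $T(x,\sigma)$ for a set of $x$ of area $\lessapprox\vartheta$. The left side of the lemma is
$$\lessapprox\Big(\frac H{R\vartheta N^2}\Big)^2\cdot\vartheta N\cdot\frac RH\cdot\vartheta\cdot(N\vartheta+\Sigma)=\frac H{RN^3}(N\vartheta+\Sigma).$$
Here
\begin{gather*}
\Sigma=\sum_\sigma\sum_{y\in P}\ \sum_{y',y''\in P\setminus\{y\}}|A_\sigma(y-y',y-y'')|,\\
A_\sigma(z,z')=\frac1R\int k_\sigma(r,z)\overline{k_\sigma(r,z')}\,\tilde\psi(r/R)\,dr,
\end{gather*}
and $\tilde\psi\ge0$ is a smooth bump supported in $[1/2,3]$. It remains to show that $\Sigma\lessapprox\Gamma^2N\vartheta$.

\emph{The supports.} The kernel $k_\sigma$ obeys \eqref{size} and \eqref{tube}. Because of the integral in $r$, it is also negligible unless $|\gamma(\omega)\cdot z|\lessapprox1/H\lesssim\alpha\vartheta$ for some $\omega\in\sigma$. Put
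$$\ell=\alpha\vartheta+\frac1{R\vartheta},\qquad b=\alpha\vartheta^2+\frac1{R\vartheta},\qquad\text{so that } b\lesssim\ell\lesssim\vartheta.$$
The vectors $\gamma$ and $n^\perp$ are transverse. So the $z$ that matter satisfy $|z|\lessapprox\ell$ and $|n_\sigma^\perp\cdot z|\lessapprox b$. By Taylor's formula, they also satisfy $|(\gamma(\omega)-\gamma_\sigma)\cdot z|\lessapprox\vartheta b$ on $\sigma$. In particular $|\gamma_\sigma\cdot z|\lessapprox\alpha\vartheta$. The frequencies of $k_\sigma(\cdot,z)$ are the numbers $\gamma(\omega)\cdot z$, and $\vartheta b\ge1/R$. Hence $A_\sigma(z,z')$ is negligible unless
\begin{equation}\label{slat}
|\gamma_\sigma\cdot(z-z')|\lessapprox\vartheta b,\qquad|z-z'|\lessapprox b.
\end{equation}

We use two elementary counts. For $z\neq0$, the number of arcs with $|\gamma_\sigma\cdot z|\le t$ is $\lesssim1+t/(\vartheta|z|)$, and the same holds with $n_\sigma^\perp$ in place of $\gamma_\sigma$. For $y\in P$, the sum of $|y-y'|^{-1}$ over $y'\in P$ with $0<|y-y'|\le t$ is $\lesssim Nt$.

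\emph{The terms $y'=y''$.} Fix $y$, and write $z=y-y'$. Suppose first that $\ell\sim\alpha\vartheta$. The number of arcs satisfying \eqref{tube} is $\lessapprox1+(R\vartheta^2|z|)^{-1}$, so \eqref{size} gives $\sum_\sigma A_\sigma(z,z)\lessapprox(R|z|)^{-1}$. The sum over $y'$ is $\lessapprox N\ell/R\sim\Gamma\vartheta$.

Suppose instead that $\ell\sim(R\vartheta)^{-1}$. The number of arcs with $|\gamma_\sigma\cdot z|\lessapprox\alpha\vartheta$ is $\lessapprox\alpha/|z|$, so $\sum_\sigma A_\sigma(z,z)\lessapprox\alpha\vartheta^2/|z|$. The sum over $y'$ is $\lessapprox\alpha\vartheta^2N\ell\sim\Gamma\vartheta$. In both cases these terms contribute $\lessapprox\Gamma N\vartheta$ to $\Sigma$.

\emph{The terms $y'\ne y''$.} By \eqref{slat}, we may assume $b\gtrapprox1/q$. Fix $y'$. Each $y''$ occurs with $\lessapprox b/|y'-y''|$ arcs, so there are $\lessapprox Nb^2$ pairs $(y'',\sigma)$. For each pair, $y-y'$ lies in a rectangle centered at the origin, of length $\lessapprox\ell$ and width $\lessapprox b$.

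If $b\sim\alpha\vartheta^2$, we use Cauchy--Schwarz and the second bound in \eqref{size}. The sum over $y$ is $\lessapprox Nb/R$, and the total for $y'$ is
$$\lessapprox N^2b^3/R\lesssim N^2\alpha^8\vartheta/R=\Gamma^2\vartheta.$$
If $b\sim(R\vartheta)^{-1}$, we use the first bound in \eqref{size}. The sum over $y$ is $\lessapprox N\ell b\vartheta^2\lesssim Nb\vartheta^3$, and the total for $y'$ is
$$\lessapprox N^2R^{-3}=\Gamma^2R^{-2/3}\lesssim\Gamma^2\vartheta.$$
Summing over $y'$ completes the proof.
\end{proof}

\subsection{Orthogonality between radii}
Let $q/R\le\beta\lesssim\alpha$, and put $W=R^{1/2}/\beta$. Let $\theta_1,\theta_2$ be arcs of length $c\beta$ at distance $\sim\beta$. The constant $c$ is small in terms of the norm and of the constants in this last relation. Define
$$G_{\theta_1,\theta_2}=\eta^2\int_R^{2R}u_{r,\theta_1}\overline{u_{r,\theta_2}}\,dr.$$

\begin{lemma}\label{orth}
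We have
$$\|G_{\theta_1,\theta_2}\|_2^2\lesssim\frac RW\sum_M\sum_\sigma\sum_J\int\Big(\int_J\mathsf e_\sigma(r,x)\,dr\Big)^2dx.$$
Here $M$ is dyadic with $1\le M\lesssim\beta R^{1/2}$. The arcs $\sigma$ subdivide $\theta_1$ and $\theta_2$ at the scale $\vartheta=\beta/M$. The intervals $J$ have length $\sim M/\beta^2$ and cover $[R,2R]$ with bounded overlap.
\end{lemma}

\begin{proof}
Cut $[R,2R]$ into intervals of length $W$ and apply Cauchy--Schwarz. Regrouping the four factors gives
\begin{equation}\label{regroup}
\|G_{\theta_1,\theta_2}\|_2^2\lesssim\frac RW\iint_{|r-r'|\le W}|\langle v_1,v_2\rangle|\,dr\,dr',\qquad v_i=\eta^2u_{r,\theta_i}\overline{u_{r',\theta_i}}.
\end{equation}
Fix $r,r'$, put $h=r-r'$, and choose $M\sim1+\beta^2|h|$. Then $M\lesssim\beta R^{1/2}$, so $\vartheta\gtrsim R^{-1/2}$.

The spectrum of $v_i$ lies within distance $2$ of the set of points $r\gamma(\omega_i)-r'\gamma(\omega_i')$ with $\omega_i,\omega_i'\in\theta_i$. Let $Z$ be the intersection of these two neighborhoods. Take $\zeta\in Z$, and any such representations of it for $i=1,2$. A chord of $\gamma$ is parallel to an intermediate tangent, so
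\begin{equation}\label{zeta}
\zeta=h\gamma(\omega_i)+t_i\,n^\perp(\bar\omega_i)+O(1),\qquad|t_i|\sim R|\omega_i-\omega_i'|,
\end{equation}
with $\bar\omega_i$ between $\omega_i$ and $\omega_i'$. Subtract the two equations and take the inner product with $n(\bar\omega_2)$:
$$t_1\sin(\bar\omega_2-\bar\omega_1)=h\int_{\omega_1}^{\omega_2}\varkappa(\omega)\sin(\bar\omega_2-\omega)\,d\omega+O(1).$$
The sine on the left has size $\sim\beta$, and the integral has size $\sim\beta^2$. Hence $|t_1|\lesssim M/\beta=1/\vartheta$. If $M$ exceeds a large constant, then moreover $|t_1|\sim\beta|h|\sim1/\vartheta$. It follows that $Z$ lies in a disk of radius $O(1/\vartheta)$, and that $|\omega_1-\omega_1'|\lesssim(R\vartheta)^{-1}\lesssim\vartheta$.

We claim that $\zeta$ determines $\omega_1$ to within $O(\vartheta)$. This is trivial if $M\lesssim1$. Otherwise, consider $F(\omega)=(\zeta-h\gamma(\omega))\cdot n(\omega)$, which satisfies
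$$F'=(\zeta-h\gamma)\cdot n^\perp,\qquad F''=-h\varkappa-F.$$
By \eqref{zeta}, we have $|F(\omega_1)|\lesssim1+t_1^2/R\lesssim1$ and $|F'(\omega_1)|\sim\beta|h|$. Also $|F''|\lesssim|h|$ on $\theta_1$. Since $c$ is small, $|F'|\sim1/\vartheta$ on all of $\theta_1$. So the part of $\theta_1$ where $|F|\lesssim1$ is an interval of length $O(\vartheta)$. This proves the claim. The same statements hold for $i=2$.

Thus, on $Z$, the function $\hat v_i$ is the sum of the Fourier transforms of $\eta^2u_{r,\sigma}\overline{u_{r',\sigma'}}$ over the pairs $\sigma,\sigma'$ at distance $O(\vartheta)$, and only $O(1)$ terms are nonzero at each point. Since $Z$ lies in a disk of radius $O(1/\vartheta)$, any function $g$ satisfies $\|\hat g\|_{L^2(Z)}\le\||g|*\phi_\vartheta\|_2$. By Cauchy--Schwarz,
$$|\langle v_1,v_2\rangle|\le\sum_{i=1,2}\|\hat v_i\|_{L^2(Z)}^2\lesssim\sum_{\dist(\sigma,\sigma')\lesssim\vartheta}\int\mathsf e_\sigma(r,x)\,\mathsf e_{\sigma'}(r',x)\,dx.$$
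Insert this in \eqref{regroup}. As $|r-r'|\lesssim M/\beta^2$, we can choose the intervals $J$ so that $r$ and $r'$ always lie in a common one. The inequality $2ab\le a^2+b^2$ then gives the lemma.
\end{proof}

\subsection{Conclusion of the proof}
Subdivide $\chi$ into arcs $\tau$ of length $\alpha$, and put
$$G=\eta^2\sum_\tau\int_R^{2R}|u_{r,\tau}|^2\,dr.$$
By \eqref{stat} and Cauchy--Schwarz over the arcs,
\begin{equation}\label{toG}
\EE(R)\lesssim\frac1R+\frac R\alpha\int G\,d\nu=\frac1R+\frac N\Gamma\int G\,d\nu.
\end{equation}
By \eqref{AH} and \eqref{L2}, $\|G\|_1\lesssim R^{-2}\int_{|\xi|\lesssim R}|\hat\mu|^2\lesssim1/N$.

The spectrum of $G$ lies in a disk of radius $O(\alpha R)$ about the origin. Make a smooth decomposition $G=G_{\rm low}+\sum_\beta G_\beta$. Here $G_{\rm low}$ has frequencies $\lesssim q$, and $G_\beta$ has frequencies $\sim\beta R$, for dyadic $\beta$ with $q/R\le\beta\lesssim\alpha$. Since $\nu$ is $q$-spread,
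\begin{equation}\label{pair}
\Big|\int G_{\rm low}\,d\nu\Big|\lesssim\|G\|_1\lesssim\frac1N,\qquad\Big|\int G_\beta\,d\nu\Big|\lesssim\frac{\beta R}q\|G_\beta\|_2.
\end{equation}
The second bound uses \eqref{L2}.

To estimate $G_\beta$, subdivide each $\tau$ into arcs $\theta$ of length $c\beta$. The spectrum of $G_{\theta_1,\theta_2}$ consists of points $r(\gamma(\omega_1)-\gamma(\omega_2))+O(1)$. So only pairs at distance $\sim\beta$ contribute to $G_\beta$. Since $\beta^2R\ge1$, the spectrum for such a pair lies within angle $O(\beta)$ of $\pm n^\perp(\omega_1)$. These sectors overlap boundedly. Apply Lemma \ref{orth}, and then Lemma \ref{conc} with $H=M/\beta^2=(\beta\vartheta)^{-1}$. This is allowed because $H\lesssim W\le R^{11/12}$. We get
$$\|G_\beta\|_2^2\lesssim\sum_{\theta_1,\theta_2}\|G_{\theta_1,\theta_2}\|_2^2\lessapprox\frac RW\cdot\frac{\Gamma^2}{\beta RN^2}=\frac{\Gamma^2}{R^{1/2}N^2}.$$
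Now $\alpha R^{3/4}/q=R^{7/12}/q=\Gamma^{-1/2}$. So \eqref{pair} gives $\int G\,d\nu\lessapprox\Gamma^{1/2}/N$, and \eqref{toG} gives $\EE(R)\lessapprox\Gamma^{-1/2}$. This proves Proposition \ref{est2}. \qed

\section{Application to the Erd\H os distance problem}\label{sec:erdos}

\begin{proof}[Proof of Corollary \ref{erdos}]
Take $q\sim N^{1/d}$ and $\delta=1/D$. Theorem \ref{discrete} or Theorem \ref{plane}(b) gives $T_\delta(P)\lesssim\delta N^3$. Tile $\RR$ by intervals $I$ of length $\delta$, and let $n_x(I)$ be the number of points of $P$ whose distance from $x$ lies in $I$. Then $\sum_x\sum_In_x(I)^2\le T_\delta(P)$. By Markov's inequality, $99\%$ of the points $x$ satisfy $\sum_In_x(I)^2\lesssim\delta N^2$. Since $\sum_In_x(I)=N$, Cauchy--Schwarz shows that $\Delta_x(P)$ meets $\gtrsim D$ of the intervals. Choose one distance from every second interval that it meets.
\end{proof}

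\end{document}
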